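\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}\newcommand{\sS}{\mathsf{S}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
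\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\kern-0.25ex|\kern-0.25ex|#1|\kern-0.25ex|\kern-0.25ex|}

\title[Non-commutative Host--Kra--Ziegler theory]{On the Host--Kra--Ziegler structure theory of tracial $W^*$-dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse theorem and a structure theorem for the third Gowers--Host--Kra seminorm of any ergodic action of a countable abelian group on a tracial von Neumann algebra. The seminorm has a characteristic subalgebra. It is a cocycle crossed product of a non-commutative torus by a countable group, and its homogeneous components are Heisenberg bimodules. As an application, triple correlation sequences of ergodic automorphisms are sums of a $2$-step nilsequence and a null sequence. In contrast with the commutative theory, every countable group occurs in the crossed product, already for a single automorphism of a II$_1$ factor. Finally, we show that the tower of characteristic subalgebras cannot in general be continued beyond this level, however the higher seminorms are extended from the commutative case.
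\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In what follows, $\Gamma$ is a countable discrete abelian group, and von Neumann algebras have separable predual. A \emph{system} $(N,\tau,\sigma)$ consists of a tracial von Neumann algebra $(N,\tau)$ and a trace-preserving action $\sigma$ of $\Gamma$. It is \emph{ergodic} if only the scalars are fixed. A \emph{subsystem} is an invariant von Neumann subalgebra $M$, and $E_M$ is the trace-preserving expectation onto it. Fix a F\o lner sequence $(F_n)$ in $\Gamma$. For $x\in N$, put $\Delta_hx=x^*\sigma_h(x)$ and
\begin{equation}\label{eq:def}
\tnorm{x}_1=|\tau(x)|,\qquad
\tnorm{x}_{k+1}^{2^{k+1}}=\limsup_n\frac1{|F_n|}\sum_{h\in F_n}\tnorm{\Delta_hx}_k^{2^k}.
\end{equation}

For a commutative ergodic system these are the Gowers--Host--Kra seminorms, and there is a tower of subsystems $Z_1\subset Z_2\subset\cdots$ such that
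\begin{equation}\label{eq:char}
\tnorm{x}_{k+1}=0\quad\Longleftrightarrow\quad E_{Z_k}(x)=0 .
\end{equation}
For $\Gamma=\Z$, the structure theorem of Host and Kra \cite{HK} and Ziegler \cite{Zi} identifies $Z_k$ with a limit of $k$-step nilsystems. The first case beyond spectral theory is $k=2$. It goes back to Conze and Lesigne \cite{CL}, see also \cite{FW}, and was settled for arbitrary $\Gamma$ by Jamneshan, Shalom, and Tao \cite{JST}. One of the main applications of this theory is the theorem of Bergelson, Host, and Kra \cite{BHK} that multiple correlation sequences are nilsequences up to null sequences.

In the non-commutative case, $Z_1$ is understood through the work of Olesen, Pedersen, and Takesaki \cite{OPT}. Austin, Eisner, and Tao \cite{AET} proved that double averages converge in ergodic $\Z$-systems. They also found the basic obstacle to going further: the elements that are almost periodic relative to a subalgebra need not form an algebra. Jamneshan and Spaas \cite{JS} characterized compact extensions by conditional Hilbert--Schmidt operators and proposed a non-commutative Host--Kra--Ziegler tower. They left open its algebraic and geometric description, for which they suggested operator-valued $2$-cocycles, and its relation to multiple ergodic averages. For matrix algebras acted on by Weyl operators, the functionals \eqref{eq:def} are, up to passing to adjoints, the quantum uniformity measures of Bu, Gu, and Jaffe \cite{BGJ}; see also \cite{GH,Un}. In that setting $Z_1$ is already the whole algebra.

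This paper constructs and describes $Z_2$ for every ergodic system, relates it to multiple correlations, and shows that $k=2$ is the largest value for which \eqref{eq:char} can hold in general.

\subsection*{Main results}

Let $(N,\tau,\sigma)$ be ergodic. Its eigenvalues form a countable group $\Lambda\subset\widehat\Gamma$, and each eigenspace is spanned by a unitary $u_\lambda$. These unitaries generate a twisted group algebra $Z_1$ of $\Lambda$, a non-commutative torus. The compact group $K=\widehat\Lambda$ acts on $Z_1$ by $\beta_z(u_\lambda)=\lambda(z)u_\lambda$.

We call a unitary $v\in N$ \emph{quadratic} if $\Delta_hv\in Z_1$ for all $h$, and if for every $z\in K$ there are $F\in\cU(Z_1)$ and $\chi\in\widehat\Gamma$ solving the Conze--Lesigne equation
\begin{equation}\label{eq:CL}
\beta_z(\Delta_hv)=\chi(h)\,F^*\,(\Delta_hv)\,\sigma_h(F)\qquad(h\in\Gamma).
\end{equation}

\begin{mthm}\label{thm:A}
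In an ergodic system, the quadratic unitaries form a group which contains $\cU(Z_1)$ and normalizes $Z_1$. Let $Z_2$ be the von Neumann algebra it generates, let $\cG$ be its quotient by $\cU(Z_1)$, and choose representatives $(v_g)_{g\in\cG}$. Then the following hold.
\begin{itemize}
\item[(i)] $\tnorm{\cdot}_3$ is a seminorm, independent of the F\o lner sequence, and $\tnorm{x}_3=0$ if and only if $E_{Z_2}(x)=0$.
\item[(ii)] $\cG$ is countable, and $L^2(Z_2)$ is the orthogonal sum of the $\Gamma$-invariant bimodules $V_g=v_gL^2(Z_1)$. Thus $Z_2$ is a subsystem and a cocycle crossed product of $Z_1$ by $\cG$.
\item[(iii)] Each $V_g$ carries an irreducible continuous projective representation of a locally compact abelian group $\sS_g$, whose commutator bicharacter identifies $\sS_g$ with its dual. The action of $\Gamma$ and the left and right multiplications by the $u_\lambda$ are given by elements of $\sS_g$. The left and right multiplications form two discrete cocompact copies of $\Lambda$ in $\sS_g$, each the annihilator of the other.
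\end{itemize}
\end{mthm}

Item (iii) says that $V_g$ is the Stone--von Neumann representation of a phase space, and a Heisenberg bimodule of the kind constructed by Rieffel \cite{Ri}. When $N$ is commutative, $\cG$ is abelian, and (i) and (ii) give the classical description of $Z_2$ by Conze--Lesigne cocycles.

Our second result extends the Bergelson--Host--Kra theorem. Nilsequences and null sequences are recalled in Section~\ref{sec:corr}.

\begin{mthm}\label{thm:B}
Let $\alpha$ be an ergodic trace-preserving automorphism of $(N,\tau)$. For $x_1,\dots,x_m\in N$ and $p_1,\dots,p_m\in\Z$, put
\[
a_n=\alpha^{p_1n}(x_1)\cdots\alpha^{p_mn}(x_m).
\]
Assume either that $m=2$ and $p_1,p_2$ are distinct and non-zero, or that all $x_j$ belong to $Z_2$.
\begin{itemize}
\item[(i)] For every $x_0\in N$, the sequence $\tau(x_0a_n)$ is the sum of a $2$-step nilsequence and a null sequence.
\item[(ii)] For every nilsequence $\psi$, the averages $\frac1{|I|}\sum_{n\in I}\psi(n)a_n$ converge in $L^2(N)$ as the length of the interval $I$ tends to infinity.
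\end{itemize}
\end{mthm}

The case $\psi=1$, $(p_1,p_2)=(1,2)$ of (ii) is the convergence theorem of \cite{AET}. For general $x_j$ the restriction to $m=2$ is necessary, since by \cite[\S2.1]{AET} the indicator function of any subset of $\Z$ arises as $\tau(x_0a_n)$ with $m=3$.

Although the correlations of $Z_2$ are nilpotent, $Z_2$ itself need not be.

\begin{mthm}\label{thm:C}
For every countable group $H$ there is an ergodic automorphism of a II$_1$ factor $N$ such that $N=Z_2$, $\cG\cong H$, and $L(H)\subset N$.
\end{mthm}

If $H$ is non-amenable, then $Z_2$ is not hyperfinite. In particular, it cannot be obtained from nilmanifolds and nilpotent groups by twisted crossed products and limits.

The last result shows that Theorem~\ref{thm:A}(i) has no analogue at any higher order.

\begin{mthm}\label{thm:D}
For every $k\geq3$ there is an ergodic $\Z$-system $N$ with no subsystem $M$ such that
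\[
\tnorm{x}_{k+1}=0\quad\Longleftrightarrow\quad E_M(x)=0
\]
holds for all $x$ belonging to commutative subsystems of $N$.
\end{mthm}

Only the classical seminorms enter this statement, so it does not depend on our choice of \eqref{eq:def}. The seminorms of \cite[\S6]{JS} are defined instead through states on tensor powers of $N$. They agree with \eqref{eq:def} for $k\leq2$, and subsystems satisfying \eqref{eq:char} are asserted there for all $k$. By Theorem~\ref{thm:D}, for $k\geq3$ no seminorm with that property can always restrict to the classical one on commutative subsystems. We use nothing from \cite[\S6]{JS}.

To prove Theorem~\ref{thm:A}, we twist the conditional Hilbert--Schmidt operators of \cite{JS} by the rotations $\beta_z$. The twisted operators replace the ergodic components of the Cartesian square. As in the classical theory \cite{FW,HK,JST}, we then use Steinhaus's theorem and the Polish group of solutions of the Conze--Lesigne equation. This only produces one-sided $Z_1$-modules of finite, possibly non-integer, dimension. The main new step is to show that they are automatically invertible bimodules. The reason is that the group of solutions, taken modulo scalars, is self-dual, and this converts the Conze--Lesigne equation on the right into one on the left.

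\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the tools we need. Sections~\ref{sec:inverse} and~\ref{sec:heis} prove Theorem~\ref{thm:A}, and Section~\ref{sec:corr} deduces Theorem~\ref{thm:B}. The systems in Theorems~\ref{thm:C} and~\ref{thm:D} are constructed in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:corr}, we fix an ergodic system $(N,\tau,\sigma)$ and write $Q=Z_1$ and $E=E_Q$. The inner product on $L^2(N)$ is $\langle x,y\rangle=\tau(x^*y)$, and $U_h$ is the unitary extending $\sigma_h$. We write $\bE_h$ for a limit of averages along a F\o lner sequence. By the mean ergodic theorem, invariant elements of $L^1(N)$ are scalars.

\subsection{The Kronecker algebra}

The projection onto the $\lambda$-eigenspace of $U$ is $\bE_h\overline{\lambda(h)}U_h$, so it maps $N$ into $N$. If $x,y\in N$ have the same eigenvalue, then $x^*y$ is a scalar. This gives the description of $Q$ in the introduction. We normalize $u_1=1$, write $L_\lambda$ and $R_\lambda$ for left and right multiplication by $u_\lambda$, and put $\hat x(\lambda)=\tau(u_\lambda^*x)$. The group $K$ is written additively. On $Q$, the action $\sigma$ is the composition of $\beta$ with the evaluation map $\Gamma\to K$, which has dense image.

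For a unitary representation $\pi$ of $\Gamma$ with eigenprojections $P_\chi$, Wiener's lemma states that, along every F\o lner sequence,
\begin{equation}\label{eq:wiener}
\bE_h|\langle\xi,\pi_h\eta\rangle|^2=\sum_{\chi\in\widehat\Gamma}|\langle P_\chi\xi,P_\chi\eta\rangle|^2 .
\end{equation}
In particular, $\tnorm{x}_2^4=\sum_\lambda|\hat x(\lambda)|^4$.

\subsection{Invariant modules}

By a \emph{module} we always mean a closed $\Gamma$-invariant right $Q$-submodule $V\subset L^2(N)$. The projection $P_V$ onto it belongs to the basic construction $\langle N,e_Q\rangle$, the commutant of the right $Q$-action, whose canonical trace we denote by $\hat\tau$. Put $\dim V=\hat\tau(P_V)$ and $\cB_V=P_V\langle N,e_Q\rangle P_V$.

We use the following facts from \cite[\S\S8--9]{AP}, see also \cite[\S2]{JS}. Every $V$ has a \emph{basis}, that is, a generating family of non-zero vectors $\xi_i$ with $E(\xi_i^*\xi_j)=\delta_{ij}q_i$ for projections $q_i\in Q$. For $\zeta\in V$ and positive $T\in\cB_V$,
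\begin{equation}\label{eq:basis}
\zeta=\sum_i\xi_iE(\xi_i^*\zeta),\quad
\norm{\zeta}_2^2=\sum_{i,\lambda}|\langle\xi_iu_\lambda,\zeta\rangle|^2,\quad
\hat\tau(T)=\sum_i\langle\xi_i,T\xi_i\rangle .
\end{equation}
The sum of the center-valued traces of the $q_i$ does not depend on the basis. It is bounded if and only if $V$ is finitely generated, in which case $V$ has a finite basis. It equals $1$ if and only if $V\cong L^2(Q)$ as a right $Q$-module.

A non-zero module is \emph{irreducible} if it has no proper non-zero submodule. Equivalently, only scalars commute with all $U_h$ and $R_\lambda$ on $V$. The next lemma adapts a standard argument for ergodic actions, cf.\ \cite{HLS}.

\begin{lemma}\label{lem:dim}
Let $V\neq0$ be a module of finite dimension $d$. Then $V$ has a finite basis, every finite basis lies in $N$, and $d\geq1$. In particular, $V$ contains an irreducible module. If $d=1$, then $V$ is irreducible and $V=vL^2(Q)$ for a unitary $v\in N$.
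\end{lemma}

\begin{proof}
Each $U_h$ maps bases to bases. So the center-valued dimension of $V$ is invariant, hence equal to the constant $d$, and $V$ has a finite basis. For any finite basis $(\xi_i)$, define
\begin{equation}\label{eq:Psi}
\Psi:\cB_V\to L^1(N),\qquad \Psi(T)=\sum_i(T\xi_i)\xi_i^* .
\end{equation}
We have $\tau(x\Psi(T))=\hat\tau(P_VxT)$ for $x\in N$. Hence $\Psi$ does not depend on the basis, and therefore $\sigma_h(\Psi(T))=\Psi(U_hTU_h^*)$. Taking $T=P_V$ gives $\sum_i\xi_i\xi_i^*=d$. Thus $\xi_i\in N$ and $1=\norm{q_i}\leq\norm{\xi_i}^2\leq d$. If $d=1$, then $V$ has a basis consisting of one vector $v$, and $vv^*=1$. The statements about irreducibility follow from the bound $d\geq1$ applied to submodules.
\end{proof}

\begin{lemma}\label{lem:inorperp}
Let $M\subset N$ be a subsystem, $V\subset L^2(N)$ a closed invariant right $M$-submodule, and $v\in N$ a unitary with $\Delta_hv\in M$ for all $h$. Then $v\in V$ or $v\perp V$.
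\end{lemma}

\begin{proof}
The vector $\zeta=P_Vv$ satisfies $U_h\zeta=\zeta\Delta_hv$. So $\zeta v^*$ is invariant, and $\zeta$ is a multiple of $v$.
\end{proof}

\subsection{Twisted Hilbert--Schmidt operators}

Let $z\in K$. A bounded operator $T$ between modules is \emph{$z$-linear} if $T(\xi a)=T(\xi)\beta_z(a)$ for all $a\in Q$. We extend such operators by zero to $L^2(N)$. If $T$ and $T'$ are $z$-linear, then $T^*T'\in\langle N,e_Q\rangle$. Let $HS_z$ be the completion of the space of $z$-linear operators with $\hat\tau(T^*T)<\infty$ for the inner product $\langle T,T'\rangle=\hat\tau(T^*T')$. The group $\Gamma$ acts unitarily on $HS_z$ by $T\mapsto U_hTU_h^*$.

For $x,y\in N$, define a $z$-linear operator by
\[
\theta^z_{x,y}(\xi)=x\,\beta_z(E(y^*\xi)).
\]
Its operator norm and its norm in $HS_z$ are at most $\norm{x}\norm{y}$, and $U_h\theta^z_{x,y}U_h^*=\theta^z_{\sigma_h(x),\sigma_h(y)}$. If $(\eta_i)$ is a basis of $L^2(N)$ and $T\in HS_z$ is bounded, then
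\begin{equation}\label{eq:pair}
\langle\theta^z_{x,y},T\rangle
=\sum_i\langle x\beta_z(E(y^*\eta_i)),T\eta_i\rangle
=\sum_i\langle x,T(\eta_iE(\eta_i^*y))\rangle=\langle x,Ty\rangle .
\end{equation}
In particular,
\begin{equation}\label{eq:fourier}
\langle\theta^z_{x,y},\theta^z_{x',y'}\rangle
=\tau\big(E(x^*x')\beta_z(E(y'^*y))\big)
=\sum_\lambda\overline{\lambda(z)}\,\widehat{x^*x'}(\lambda)\,\overline{\widehat{y^*y'}(\lambda)} .
\end{equation}

\section{The third seminorm and Conze--Lesigne modules}\label{sec:inverse}

In this section, we prove an inverse theorem at the level of modules. For $x\in N$, let $\theta_x^{z,\chi}$ be the projection of $\theta^z_{x,x}$ onto the $\chi$-eigenspace of $HS_z$.

\begin{proposition}\label{prop:formula}
For $x,y\in N$ and every F\o lner sequence,
\[
\bE_h\tnorm{x^*\sigma_h(y)}_2^4=\int_K\sum_\chi|\langle\theta_x^{z,\chi},\theta_y^{z,\chi}\rangle|^2\,dz .
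\]
In particular, $\tnorm{x}_3^8=\int_K\sum_\chi\norm{\theta_x^{z,\chi}}^4dz$, and $\tnorm{\cdot}_3$ is a seminorm.
\end{proposition}

\begin{proof}
By \eqref{eq:fourier} and Parseval's identity on $K$,
\[
\int_K|\langle\theta^z_{x,x},U_h\theta^z_{y,y}U_h^*\rangle|^2dz=\tnorm{x^*\sigma_h(y)}_2^4 .
\]
The formula follows by averaging over $h$, using \eqref{eq:wiener} in $HS_z$ and dominated convergence.

Let $[x,y]$ be the fourth root of either side. It is subadditive in each variable by Minkowski's inequality, and $[x,x]=\tnorm{x}_3^2$. The Cauchy--Schwarz inequality on the right-hand side gives $[x,y]\leq\tnorm{x}_3\tnorm{y}_3$. Hence $\tnorm{x+y}_3^2\leq(\tnorm{x}_3+\tnorm{y}_3)^2$.
\end{proof}

\begin{definition}
Let $V$ be an irreducible module of finite dimension. A \emph{Weyl operator} of $V$ is a unitary $S$ on $V$ which is $r(S)$-linear for some $r(S)\in K$ and satisfies $U_hSU_h^*=\chi_S(h)S$ for some $\chi_S\in\widehat\Gamma$. We denote the group of Weyl operators by $\cW(V)$. We call $V$ a \emph{Conze--Lesigne module} if $r:\cW(V)\to K$ is onto.
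\end{definition}

Weyl operators are exactly the unitaries that commute up to scalars with all $U_h$ and $R_\lambda$. So $\cW(V)$ is a closed subgroup of the Polish group $\cU(V)$, it contains the restrictions of the $U_h$ and $R_\lambda$, and $r$ is a continuous homomorphism. If $r$ is onto, it is open by the open mapping theorem for Polish groups.

\begin{proposition}\label{prop:inverse}
An element $x\in N$ satisfies $\tnorm{x}_3=0$ if and only if it is orthogonal to every Conze--Lesigne module.
\end{proposition}

\begin{proof}
Suppose $P_Vx\neq0$ for a Conze--Lesigne module $V$. Each $S\in\cW(V)$ is an eigenvector in $HS_{r(S)}$. By \eqref{eq:pair}, its inner product with $\theta^{r(S)}_{x,x}$ is $\langle P_Vx,SP_Vx\rangle$, which is non-zero for $S$ near the identity. As $r$ is open, $\sum_\chi\norm{\theta_x^{z,\chi}}^4>0$ on a non-empty open subset of $K$. Thus $\tnorm{x}_3>0$.

For the converse, let $\cA$ be the closed span of all finite-dimensional modules. Let $(V_i)$ be a maximal orthogonal family of irreducible finite-dimensional modules, which is countable. Then $\cA=\bigoplus_iV_i$. Indeed, otherwise some finite-dimensional module would have non-zero projection onto the orthogonal complement of the $V_i$. The closure of this projection is a finitely generated module, and so it contains an irreducible one by Lemma~\ref{lem:dim}.

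Suppose that $\theta_x^{z,\chi}\neq0$. Let $T$ be a weak operator limit point of the uniformly bounded averages
\[
\frac1{|F_n|}\sum_{h\in F_n}\overline{\chi(h)}\,U_h\theta^z_{x,x}U_h^* ,
\]
which converge to $\theta_x^{z,\chi}$ in $HS_z$. Then $T$ is $z$-linear and $U_hTU_h^*=\chi(h)T$. Moreover, $\hat\tau(T^*T)<\infty$ by lower semicontinuity, and $\langle x,Tx\rangle=\norm{\theta_x^{z,\chi}}^2\neq0$ by \eqref{eq:pair}. The spectral subspaces of $T^*T$ for the intervals $[\varepsilon,\infty)$, $\varepsilon>0$, are finite-dimensional modules. They are finitely generated, and hence so are their images under $T$. Thus $T=P_\cA TP_\cA$.

It follows that $\langle P_{V_i}x,TP_{V_j}x\rangle\neq0$ for some $i,j$. In particular, $P_{V_j}x\neq0$. By irreducibility, $P_{V_i}TP_{V_j}$ is a non-zero multiple of a $z$-linear unitary $V_j\to V_i$ which commutes with the $U_h$ up to scalars. Two such unitaries, for $z$ and $z'$, differ by a Weyl operator of $V_j$. So the elements $z$ that lead to a given pair $(i,j)$ lie in one coset of $K_j=r(\cW(V_j))$.

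If $\tnorm{x}_3>0$, this applies to a set of $z$ of positive measure. The groups $K_j$ are analytic, hence measurable, and there are countably many pairs $(i,j)$. So $K_j$ has positive measure for some $j$ with $P_{V_j}x\neq0$. By Steinhaus's theorem, $K_j$ is open. It also contains the dense subgroup $\{r(U_h)\mid h\in\Gamma\}$. Hence $K_j=K$, and $V_j$ is a Conze--Lesigne module.
\end{proof}

\section{Heisenberg bimodules and the structure theorem}\label{sec:heis}

We now determine the structure of Conze--Lesigne modules. Fix one such module $V$, with dimension $d$ and finite basis $(\xi_i)$. Each $S\in\cW(V)$ satisfies
\begin{equation}\label{eq:semi}
E((S\xi)^*S\eta)=\beta_{r(S)}(E(\xi^*\eta))\qquad(\xi,\eta\in V).
\end{equation}
So $S$ maps bases to bases, and by Lemma~\ref{lem:dim} it preserves the dense subspace $V\cap N=\sum_i\xi_iQ$.

\subsection{The phase space}

By irreducibility, the commutator $b(S,S')=SS'S^*S'^*$ of two Weyl operators is a scalar. Thus $\sS=\cW(V)/\bT$ is an abelian Polish group, and $b$ is a continuous bicharacter on it. Let $D\subset\sS$ be the image of $\{R_\lambda\mid\lambda\in\Lambda\}$, and let $D'\subset\sS$ be the kernel of $r$. Since $\chi_{R_\lambda}=\lambda$, we have $D\cong\Lambda$. We use the same letter for a Weyl operator and its class in $\sS$.

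\begin{lemma}\label{lem:phase}
The group $\sS$ is locally compact, and $S\mapsto b(S,\cdot)$ is an isomorphism onto its dual. The subgroups $D$ and $D'$ are discrete and cocompact, and each is the annihilator of the other. Moreover, $S\to0$ weakly as $S\to\infty$ in $\sS$.
\end{lemma}

\begin{proof}
A non-scalar Weyl operator $T$ with $r(T)=0$ lies in $\cB_V$, and $\chi_T\neq1$ by irreducibility. Hence $\sum_i\langle\xi_i,T\xi_i\rangle=\hat\tau(T)=0$. This shows that $D'$ is discrete. As $r$ is open, $\sS$ is locally compact and $\sS/D'\cong K$. We normalize Haar measure by $\int_\sS f=\int_K\sum_{r(S)=z}f(S)\,dz$.

The same observation shows that the elements of a fiber $r^{-1}(z)\subset\sS$ are orthogonal in $HS_z$, with squared norm $d$. For $\xi,\eta\in V\cap N$, Bessel's inequality together with \eqref{eq:pair} and \eqref{eq:fourier} gives
\begin{equation}\label{eq:square}
\int_\sS|\langle\xi,S\eta\rangle|^2dS\leq d\int_K\norm{\theta^z_{\xi,\eta}}_{HS_z}^2\,dz=d\,\norm{\xi}_2^2\norm{\eta}_2^2 .
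\end{equation}

For $\xi,\eta\in N$, the numbers $\langle R_\lambda\xi,\eta\rangle=\widehat{\xi^*\eta}(\lambda)$ are square-summable. So $R_\lambda\to0$ weakly as $\lambda\to\infty$, and $D$ is discrete. Take $\eta\in V\cap N$ with $\norm{\eta}_2=1$. By \eqref{eq:basis}, $\sum_{i,\lambda}|\langle\xi_i,R_\lambda^*S\eta\rangle|^2=1$ for every $S$. Integrating over $\sS/D$ and using \eqref{eq:square}, we find
\[
\operatorname{vol}(\sS/D)=\sum_i\int_\sS|\langle\xi_i,S\eta\rangle|^2dS\leq d^2 .
\]
A locally compact group of finite Haar measure is compact, so $D$ is cocompact. The last assertion of the lemma now follows from the one for the $R_\lambda$.

The map $j:S\mapsto b(S,\cdot)$ is continuous, and it is injective by irreducibility. By antisymmetry of $b$, its image is then dense in $\widehat\sS$. Since $b(S,R_\lambda)=\lambda(r(S))$, the group $j(D)$ is exactly the annihilator of $D'$, and in particular it is closed. As $D$ is cocompact, $j(\sS)$ is the sum of $j(D)$ and a compact set, so it is closed as well. Hence $j$ is bijective, and it is an isomorphism by the open mapping theorem.
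\end{proof}

\subsection{From right modules to bimodules}

\begin{lemma}\label{lem:left}
The following statements hold.
\begin{itemize}
\item[(i)] $\xi\eta^*\in Q$ for all $\xi,\eta\in V\cap N$.
\item[(ii)] For every $z\in K$ there is $S\in\cW(V)$ with $(S\xi)(S\eta)^*=\beta_z(\xi\eta^*)$ for all $\xi,\eta\in V\cap N$.
\end{itemize}
\end{lemma}

\begin{proof}
Conjugation by a Weyl operator preserves $\cB_V$ and $\hat\tau$, and conjugation by $R_\lambda$ is trivial on $\cB_V$. We obtain a continuous action of the compact abelian group $\sS/D$ on $\cB_V$. Its eigenoperators span a dense subspace of $L^2(\cB_V,\hat\tau)$. They commute with the $U_h$ up to scalars, so by irreducibility they are multiples of Weyl operators. Thus $D'$ spans a dense subspace of $L^2(\cB_V,\hat\tau)$.

The map $\Psi$ in \eqref{eq:Psi} is continuous for the $2$-norms, since the $\xi_i$ are bounded. For $T\in D'$, equivariance gives $\sigma_h(\Psi(T))=\chi_T(h)\Psi(T)$. So $\Psi(T)\in\C u_{\chi_T}$ if $\chi_T\in\Lambda$, and $\Psi(T)=0$ otherwise. Hence $\Psi$ takes values in $L^2(Q)$. Since $\Psi(\theta^0_{\xi,\eta})=\sum_i\xi E(\eta^*\xi_i)\xi_i^*=\xi\eta^*$, this proves (i).

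Given $z\in K$, consider the character $T\mapsto\chi_T(z)$ of the discrete subgroup $\{T\in D'\mid\chi_T\in\Lambda\}$. It extends to $\sS$, so by Lemma~\ref{lem:phase} it is the restriction of $b(S,\cdot)$ for some $S$. For every $T\in D'$ we then have
\[
\Psi(STS^*)=b(S,T)\Psi(T)=\beta_z(\Psi(T)).
\]
By density, $\Psi(STS^*)=\beta_z(\Psi(T))$ for all $T\in\cB_V$. Finally, $S\theta^0_{\xi,\eta}S^*=\theta^0_{S\xi,S\eta}$ by \eqref{eq:semi}, which gives (ii).
\end{proof}

The following proposition is the heart of the proof of Theorem~\ref{thm:A}.

\begin{proposition}\label{prop:bimodule}
Every Conze--Lesigne module is of the form $V=vL^2(Q)$ for a unitary $v\in N$ with $vQv^*=Q$. Moreover, $V^*=v^*L^2(Q)$ is a Conze--Lesigne module.
\end{proposition}

\begin{proof}
We start with an observation. If $X$ is a module with $\zeta^*\zeta'\in L^1(Q)$ for all $\zeta,\zeta'\in X$, then $\dim X\leq1$. Indeed, a basis $(\zeta_i)$ of $X$ satisfies $\zeta_i^*\zeta_j=\delta_{ij}q_i$. So it consists of partial isometries with orthogonal ranges, and $\dim X=\sum_i\tau(\zeta_i\zeta_i^*)\leq1$.

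Let $W$ be the closed span of $Q(V\cap N)$. Both $W$ and $W^*$ are modules. By Lemma~\ref{lem:left}(i), $ww'^*\in L^1(Q)$ for all $w,w'\in W$. So $\dim W^*\leq1$, and $W^*$ is irreducible by Lemma~\ref{lem:dim}.

Given $z\in K$, choose $S$ as in Lemma~\ref{lem:left}(ii). For finitely many $a_j\in Q$ and $\eta_j\in V\cap N$,
\[
\Big\|\sum_j\beta_z(a_j)S\eta_j\Big\|_2^2=\sum_{i,j}\tau\big(\beta_z(a_i\eta_i\eta_j^*a_j^*)\big)=\Big\|\sum_ja_j\eta_j\Big\|_2^2 .
\]
Therefore $a\eta\mapsto\beta_z(a)S\eta$ extends to a unitary $\tilde S$ on $W$, which commutes with the $U_h$ up to scalars. The map $w^*\mapsto(\tilde Sw)^*$ is a $z$-linear Weyl operator of $W^*$. Hence $W^*$ is a Conze--Lesigne module.

We may now apply Lemma~\ref{lem:left}(i) to $W^*$. It yields $w^*w'\in L^1(Q)$ for all $w,w'\in W$, so $\dim W\leq1$. Since $V\subset W$, Lemma~\ref{lem:dim} gives $V=W=vL^2(Q)$ with $v$ unitary. Our two applications of Lemma~\ref{lem:left}(i) now read $vQv^*\subset Q$ and $v^*Qv\subset Q$.
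\end{proof}

\subsection{Products}

It follows that $\cB_V$ consists of the left multiplications by elements of $Q$, so that $D'$ is the image of $\{L_\lambda\mid\lambda\in\Lambda\}$. For $S\in\cW(V)$, define $l(S)\in K$ by $b(S,L_\lambda)=\lambda(l(S))$. Then
\[
S(a\xi a')=\beta_{l(S)}(a)\,(S\xi)\,\beta_{r(S)}(a')\qquad(a,a'\in Q,\ \xi\in V).
\]
The continuous homomorphism $l$ is onto by Lemma~\ref{lem:phase}. By \eqref{eq:semi}, $Sv=vF$ for a unitary $F\in Q$, and
\begin{equation}\label{eq:SF}
S(va)=vF\beta_{r(S)}(a)\qquad(a\in Q).
\end{equation}
In particular, Weyl operators preserve the operator norm on $vQ$.

\begin{lemma}\label{lem:product}
Let $V_j=v_jL^2(Q)$, $1\leq j\leq m$, be Conze--Lesigne modules, with $v_j$ unitary. Then so is $V=v_1\cdots v_mL^2(Q)$. If $S_j\in\cW(V_j)$ satisfy $r(S_j)=l(S_{j+1})$ for $j<m$, then there is a unique $\Pi=\Pi(S_1,\dots,S_m)\in\cW(V)$ with
\[
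\Pi(\eta_1\cdots\eta_m)=(S_1\eta_1)\cdots(S_m\eta_m)\qquad(\eta_j\in v_jQ),
\]
and $r(\Pi)=r(S_m)$.
\end{lemma}

\begin{proof}
By induction we may assume $m=2$. We have $\Delta_h(v_1v_2)=v_2^*(\Delta_hv_1)v_2\,\Delta_hv_2\in Q$, so $V$ is a module of dimension $1$. Since $S_1v_1\in v_1\cU(Q)$, the formula $\Pi(v_1\eta)=(S_1v_1)(S_2\eta)$, $\eta\in V_2$, defines a unitary on $V$. For $a\in Q$,
\[
\Pi(v_1a\eta)=(S_1v_1)\beta_{l(S_2)}(a)S_2\eta=S_1(v_1a)\,S_2\eta .
\]
This is the required identity, and it shows that $\Pi$ is an $r(S_2)$-linear Weyl operator. For every $S_2$ there is $S_1$ with $r(S_1)=l(S_2)$, so $r:\cW(V)\to K$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $v$ be a unitary with $\Delta_hv\in Q$ for all $h$. The $z$-linear unitaries of the module $vL^2(Q)$ are the maps $S(va)=vF\beta_z(a)$ with $F\in\cU(Q)$. For such a map, the relation $SU_h=\chi(h)U_hS$ is exactly \eqref{eq:CL}. Thus a unitary $v$ is quadratic if and only if $vL^2(Q)$ is a Conze--Lesigne module. This holds for $v=1$, and hence for all $v\in\cU(Q)$.

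By Proposition~\ref{prop:bimodule} and Lemma~\ref{lem:product}, the quadratic unitaries form a group normalizing $Q$, and $g\mapsto V_g$ is a bijection from $\cG$ onto the set of Conze--Lesigne modules. Distinct $V_g$ are orthogonal by Lemma~\ref{lem:inorperp}, so $\cG$ is countable. We have $v_gv_{g'}\in\cU(Q)v_{gg'}$, and $E(v_g)=0$ for $g\neq1$. The span of the sets $v_gQ$ is therefore a dense $^*$-subalgebra of $Z_2$, and (ii) follows. Now (i) follows from Propositions~\ref{prop:formula} and~\ref{prop:inverse}. Item (iii) is Lemma~\ref{lem:phase} together with the identification of $D'$ above.
\end{proof}

\section{Multiple correlation sequences}\label{sec:corr}

In this section, $\Gamma=\Z$ and $\alpha=\sigma_1$. A \emph{basic $s$-step nilsequence} is a sequence $F(\cL t^n)$, where $t$ belongs to an $s$-step nilpotent Lie group $\cH$, not necessarily connected, $\cL\subset\cH$ is a discrete cocompact subgroup, and $F$ is continuous on $\cL\backslash\cH$. An \emph{$s$-step nilsequence} is a uniform limit of basic ones. We also allow $F$ to take values in a Hilbert space. A bounded scalar sequence $\nu$ is \emph{null} if $\frac1{|I|}\sum_{n\in I}|\nu(n)|\to0$ as the length of the interval $I$ tends to infinity.

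Scalar $s$-step nilsequences form an algebra, they are uniformly recurrent, and their averages over long intervals converge, see \cite{BHK}. Uniform recurrence gives $\norm{\psi}_\infty\leq\norm{\psi+\nu}_\infty$ for a nilsequence $\psi$ and a null sequence $\nu$. Hence the sums of a $2$-step nilsequence and a null sequence form a closed subspace of $\ell^\infty(\Z)$.

Call a bounded sequence $(a_n)$ in $L^2(N)$ \emph{negligible} if $\frac1{|I|}\sum_{n\in I}\psi(n)a_n\to0$ as $|I|\to\infty$ for every bounded scalar sequence $\psi$. Choosing $\psi$ to cancel phases shows that $\tau(x_0a_n)$ is then null for every $x_0\in N$.

\begin{lemma}\label{lem:control}
Let $p,q$ be distinct non-zero integers and $x,y\in N$. If $E_{Z_2}(x)=0$ or $E_{Z_2}(y)=0$, then $a_n=\alpha^{pn}(x)\alpha^{qn}(y)$ is negligible.
\end{lemma}

\begin{proof}
Passing to adjoints if necessary, we may assume $E_{Z_2}(x)=0$, that is, $\tnorm{x}_3=0$. Put $w_h=\alpha^{qh}(y)y^*$. By the trace property,
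\[
\langle a_n,a_{n+h}\rangle=\tau\big(\Delta_{ph}x\cdot\alpha^{(q-p)n}(w_h)\big).
\]
For $f,w\in N$, \eqref{eq:wiener} and the Cauchy--Schwarz inequality give $\bE_n|\tau(f\alpha^n(w))|^2\leq\tnorm{f}_2^2\norm{w}^2$. Restricting to multiples of $q-p$, we obtain
\[
\limsup_{|I|\to\infty}\frac1{|I|}\sum_{n\in I}|\langle a_n,a_{n+h}\rangle|\leq|q-p|^{1/2}\norm{y}^2\,\tnorm{\Delta_{ph}x}_2 .
\]
Since $\bE_h\tnorm{\Delta_hx}_2^4=0$, the averages over $h$ of the right-hand side tend to $0$. The van der Corput lemma, applied to $\psi(n)a_n$, finishes the proof.
\end{proof}

We need the following standard reduction to Lie groups.

\begin{lemma}\label{lem:lie}
Let $\cH$ be a second countable locally compact group whose commutators lie in a central circle $\bT$. Let $\cL$ be a closed cocompact subgroup with $\cL\cap\bT=\{1\}$. If $t\in\cH$ and $F$ is a continuous Hilbert space valued function on $\cL\backslash\cH$, then $F(\cL t^n)$ is a $2$-step nilsequence.
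\end{lemma}

\begin{proof}
The group $\cL$ is abelian. So the commutator defines a continuous homomorphism from $\cL$ to the discrete dual of $\cH/\cL\bT$. Its kernel is open in $\cL$ and central in $\cH$. Dividing by it, we may assume that $\cL$ is discrete. Choose a compact neighborhood $\Omega$ of the identity which contains $t$ and $\bT$ and satisfies $\cL\Omega=\cH$. Replacing $\cH$ by the open subgroup generated by $\Omega$, and intersecting $\cL$ with it, does not change $\cL\backslash\cH$.

Every sufficiently small compact subgroup $C$ is now central, since for $\omega\in\Omega$ the set $[C,\omega]$ is a small subgroup of $\bT$. By the Gleason--Yamabe theorem, every neighborhood of the identity contains a compact subgroup $C$ which is normal in an open subgroup with Lie quotient. For small such $C$, the group $\cH/C$ is therefore a $2$-step nilpotent Lie group, in which the image of $\cL$ is discrete and cocompact. The averages of $F$ over $C$ converge uniformly to $F$ as $C$ shrinks.
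\end{proof}

\begin{proposition}\label{prop:dichotomy}
Let $x_j\in v_{g_j}Q$ and $p_j\in\Z$ for $1\leq j\leq m$. Then $a_n=\alpha^{p_1n}(x_1)\cdots\alpha^{p_mn}(x_m)$ is negligible or is an $L^2(N)$-valued $2$-step nilsequence.
\end{proposition}

\begin{proof}
Let $\cW$ be the quotient of $\prod_j\cW(V_{g_j})$ by the group of scalar tuples with product $1$. It is locally compact, and its commutators lie in the central circle $\bT$ of scalars. By \eqref{eq:SF}, the map
\[
\Phi:\cW\to L^2(N),\qquad\Phi(S_1,\dots,S_m)=(S_1x_1)\cdots(S_mx_m),
\]
is continuous. We have $a_n=\Phi(t^n)$ for $t=(U_{p_1},\dots,U_{p_m})$.

The homomorphism $\cW\to K^{m-1}$ with coordinates $r(S_j)-l(S_{j+1})$ is onto, hence open. So its kernel $\cC$ satisfies $\cW=\cC\Omega$ for a compact set $\Omega$. Put $g=g_1\cdots g_m$. Lemma~\ref{lem:product} gives a continuous homomorphism $\Pi:\cC\to\cW(V_g)$ which is the identity on $\bT$ and satisfies
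\[
\Phi(CS)=\Pi(C)\Phi(S)\qquad(C\in\cC,\ S\in\cW).
\]
It is onto, because $r\circ\Pi$ is onto and $\Pi(L_\lambda,1,\dots,1)=L_\lambda$. Let $\cL=\ker\Pi$. Then $\Phi$ is a function on $\cL\backslash\cW$. By the open mapping theorem, $\Pi$ identifies the closed subgroup $\cC/\cL\bT$ of the locally compact abelian group $Y=\cW/\cL\bT$ with $\sS_g$.

By Weil's lemma \cite[Theorem~9.1]{HR}, either $t$ generates a relatively compact subgroup of $Y$, or $t^n\to\infty$ in $Y$ as $|n|\to\infty$. In the first case, let $\cH\subset\cW$ be the preimage of the closure of that subgroup. Lemma~\ref{lem:lie} shows that $(a_n)$ is a $2$-step nilsequence.

In the second case, write $t^n=C_n\omega_n$ with $C_n\in\cC$ and $\omega_n\in\Omega$. Then
\[
\langle a_n,a_{n'}\rangle=\langle\Phi(\omega_n),\Pi(C_n^{-1}C_{n'})\Phi(\omega_{n'})\rangle .
\]
As $|n-n'|\to\infty$, we have $C_n^{-1}C_{n'}\to\infty$ in $Y$. So $\Pi(C_n^{-1}C_{n'})\to0$ weakly by Lemma~\ref{lem:phase}. Since $\Phi(\Omega)$ is compact, $\langle a_n,a_{n'}\rangle\to0$. Expanding the squared norm of a weighted average shows that $(a_n)$ is negligible.
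\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The bounded sequences in $L^2(N)$ satisfying (i) and (ii) form a linear space closed under uniform limits. It contains the negligible sequences. It also contains the $L^2(N)$-valued $2$-step nilsequences, since these are uniformly approximated by their finite-dimensional projections.

By Lemma~\ref{lem:control}, it suffices to treat $x_j\in Z_2$. By Kaplansky's density theorem, each $x_j$ is a $\norm{\cdot}_2$-limit of a bounded sequence in the span of the sets $v_gQ$. The corresponding products approximate $a_n$ uniformly in $n$. The theorem now follows from multilinearity and Proposition~\ref{prop:dichotomy}.
\end{proof}

\section{Non-nilpotent systems and the end of the tower}\label{sec:ex}

\subsection{Systems with a prescribed group}

The next construction starts from a variant of the twisted group algebras of $\Z^2\rtimes SL_2(\Z)$ studied in \cite{NPS}. It carries an inner action of $\Z^2$, which we suspend along an irrational direction. We write $e(t)=e^{2\pi it}$.

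\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $R=\Z[H]$. Choose an additive map $\phi:R\to\R$ such that $1$ and the numbers $\phi(g)$, $g\in H$, are rationally independent. Let $P$ be the twisted group von Neumann algebra of $R\times R$ generated by unitary representations $X$ and $Y$ of the additive group of $R$ with
\[
X_aY_b=e(\phi(ab))Y_bX_a .
\]
The group $H$ acts on $P$ by $X_a\mapsto X_{ag^{-1}}$ and $Y_b\mapsto Y_{gb}$. Let $M=P\rtimes H$, with canonical unitaries $w_g$. The automorphisms $\gamma_1=\Ad X_1$ and $\gamma_2=\Ad Y_1$ of $M$ commute, and
\begin{equation}\label{eq:gamma}
\begin{split}
\gamma_1^n\gamma_2^m(X_aY_b)&=e(n\phi(b)-m\phi(a))X_aY_b,\\
\gamma_1^n\gamma_2^m(w_g)&\in\bT\,w_gX_{n(g-1)}Y_{m(g^{-1}-1)} .
\end{split}
\end{equation}
For $g\neq1$, the line spanned by the basis vector $w_gX_aY_b$ has infinite $\gamma_1$-orbit. So only scalars are fixed by both $\gamma_1$ and $\gamma_2$. As these automorphisms are inner, $M$ is a factor.

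Choose $s\in\R$ outside the field generated by $\phi(R)$, and $s'\in\R$ outside the field generated by $\phi(R)$ and $s$. Put
\[
N_0=\{f\in L^\infty(\R)\,\bar\otimes\,M\mid f(t+1)=\gamma_2(f(t))\},
\]
with trace $\int_0^1\tau(f(t))\,dt$. Let $N=N_0\rtimes\Z$ be the crossed product by the translation $f\mapsto f(\cdot+s)$, implemented by a unitary $y$. This translation acts freely and ergodically on the center $L^\infty(\R/\Z)$ of $N_0$, so $N$ is a II$_1$ factor. Define an automorphism $\alpha$ of $N$ by
\[
\alpha(f)(t)=\gamma_1(f(t+s)),\qquad\alpha(y)=e(s')y .
\]

For $j\in\Z$ and $a,b\in R$, the function $f_{j,a,b}(t)=e((j-\phi(a))t)X_aY_b$ belongs to $N_0$. The unitaries $f_{j,a,b}\,y^i$ form an orthonormal basis of the subalgebra $Q$ generated by $y$ and the $P$-valued functions. They are eigenoperators of $\alpha$, with eigenvalues
\[
e\big(\phi(b)+s(j-\phi(a))+s'i\big).
\]
By the choice of $\phi$, $s$, and $s'$, this equals $1$ only if $i,j,a,b$ all vanish.

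The unitaries $v_g(t)=\gamma_2^{\lfloor t\rfloor}(w_g)$ form a representation of $H$ in $N_0$ which generates a copy of $L(H)$, and $L^2(N)=\bigoplus_gv_gL^2(Q)$. By \eqref{eq:gamma}, for $t\in[0,1)$ we have
\begin{equation}\label{eq:bracket}
(\Delta_nv_g)(t)=c_{g,n,m}\,X_{n(g-1)}Y_{m(g^{-1}-1)},\qquad m=\lfloor t+ns\rfloor,
\end{equation}
with constants $c_{g,n,m}\in\bT$. Fix $g\neq1$, and let $\cK_a$ be the closed span of the $v_gf_{j,a,b}\,y^i$ over all $i,j,b$. By \eqref{eq:bracket}, $\alpha$ maps $\cK_a$ into $\cK_{a+g-1}$. So there are no eigenvectors in $v_gL^2(Q)=\bigoplus_a\cK_a$. Hence $\alpha$ is ergodic and $Z_1=Q$.

For each $n$, the integer $m$ in \eqref{eq:bracket} takes at most two values, one of them on an interval $I\subset[0,1)$ of length at least $1/2$. For this value of $m$, put $a=n(g-1)$ and $b=m(g^{-1}-1)$, and choose $j$ with $|j-\phi(a)|\leq1/2$. Then
\[
\tnorm{\Delta_nv_g}_2\geq|\langle f_{j,a,b},\Delta_nv_g\rangle|=\Big|\int_Ie((\phi(a)-j)t)\,dt\Big|\geq\frac1\pi .
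\]
Thus $\tnorm{v_g}_3>0$. By Proposition~\ref{prop:inverse} and Lemma~\ref{lem:inorperp}, $v_g$ belongs to a Conze--Lesigne module. By irreducibility this module is $v_gL^2(Q)$, so $v_g$ is quadratic. As these modules span $L^2(N)$, we conclude that $N=Z_2$ and $\cG\cong H$.
\end{proof}

\subsection{Higher orders}

The obstruction in Theorem~\ref{thm:D} is that the commutator of two polynomial unitaries of degree $k$ can have degree $2k-2$. This exceeds $k$ exactly when $k\geq3$.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $G$ be the group of triples $(f,g,p)$ of polynomials in $\Z[t]$ with $\deg f,\deg g\leq k$ and $\deg p\leq2k-2$, under the law
\[
(f_1,g_1,p_1)(f_2,g_2,p_2)=(f_1+f_2,\ g_1+g_2,\ p_1+p_2+f_1'g_2').
\]
Here primes denote derivatives. The constant triples form a central subgroup $C\cong\Z^3$. Extend an injective character of $C$ by zero to a trace on $G$. Let $(N,\tau)$ be the von Neumann algebra of the associated GNS representation $\gamma\mapsto w_\gamma$. Elements of $C$ act as scalars, and a transversal of $G/C$ gives an orthonormal basis of $L^2(N)$. The substitution $t\mapsto t+1$ is an automorphism of $G$ fixing $C$ pointwise, so it induces a trace-preserving automorphism $\alpha$ of $N$.

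If some coordinate of $\gamma$ has degree at least $2$, then the coset $\gamma C$ has infinite orbit. Otherwise, $\alpha(w_\gamma)=w_cw_\gamma$, where $c\in C$ is the triple of slopes of $\gamma$. The scalar $w_c$ differs from $1$ unless $\gamma\in C$. Hence $\alpha$ is ergodic.

For $i=1,2,3$, write $w_i(p)$ for the unitary whose $i$-th coordinate is $p$ and whose other coordinates vanish. For fixed $i$, these unitaries generate a commutative subsystem, and $\Delta_hw_i(p)=w_i(p(\cdot+h)-p)$. Each difference with $h\neq0$ lowers the degree of a non-constant polynomial by exactly one. Therefore
\[
\tnorm{w_i(p)}_{k+1}=\begin{cases}1&\text{if }\deg p\leq k,\\0&\text{if }\deg p>k.\end{cases}
\]

Suppose that $M$ is a subsystem with the property in the statement. We claim that $w_i(p)\in M$ whenever $\deg p\leq k$. This is clear for constant $p$. In general, $\Delta_hw_i(p)\in M$ by induction on the degree, and $E_M(w_i(p))\neq0$ by assumption. So the claim follows from Lemma~\ref{lem:inorperp} with $V=L^2(M)$. Consequently, $M$ contains the commutator
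\[
w_1(t^k)\,w_2(t^k)\,w_1(t^k)^*\,w_2(t^k)^*=w_3(k^2t^{2k-2}).
\]
But $2k-2>k$, so $E_M$ annihilates this unitary. This contradiction finishes the proof.
\end{proof}

\begin{remark}
For $k\geq3$, Theorem~\ref{thm:D} leaves room for an inverse theorem for $\tnorm{\cdot}_{k+1}$ in which the structured elements do not form an algebra. We do not prove such a result here. Finite-dimensional examples suggest that it would look quite different from Theorem~\ref{thm:A}. For matrix algebras, the extremal unitaries form the Clifford hierarchy \cite{BGJ}, and the triangle inequality can fail from the fifth functional on \cite{Un}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AP} C. Anantharaman and S. Popa, \emph{An introduction to II$_1$ factors}, book manuscript.

\bibitem{AET} T. Austin, T. Eisner, and T. Tao, Nonconventional ergodic averages and multiple recurrence for von Neumann dynamical systems, \emph{Pacific J. Math.} 250 (2011), 1--60.

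\bibitem{BHK} V. Bergelson, B. Host, and B. Kra, Multiple recurrence and nilsequences, with an appendix by I. Ruzsa, \emph{Invent. Math.} 160 (2005), 261--303.

\bibitem{BGJ} K. Bu, W. Gu, and A. Jaffe, Quantum higher order Fourier analysis and the Clifford hierarchy, arXiv:2508.15908.

\bibitem{CL} J.-P. Conze and E. Lesigne, Sur un th\'eor\`eme ergodique pour des mesures diagonales, \emph{C. R. Acad. Sci. Paris S\'er. I} 306 (1988), 491--493.

\bibitem{FW} H. Furstenberg and B. Weiss, A mean ergodic theorem for $\frac1N\sum_{n=1}^Nf(T^nx)g(T^{n^2}x)$, in \emph{Convergence in ergodic theory and probability}, de Gruyter, 1996, 193--227.

\bibitem{GH} W. T. Gowers and O. Hatami, Inverse and stability theorems for approximate representations of finite groups, \emph{Sb. Math.} 208 (2017), 1784--1817.

\bibitem{HR} E. Hewitt and K. A. Ross, \emph{Abstract harmonic analysis I}, Springer, 1963.

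\bibitem{HLS} R. H\o egh-Krohn, M. B. Landstad, and E. St\o rmer, Compact ergodic groups of automorphisms, \emph{Ann. of Math.} 114 (1981), 75--86.

\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds, \emph{Ann. of Math.} 161 (2005), 397--488.

\bibitem{JST} A. Jamneshan, O. Shalom, and T. Tao, The structure of arbitrary Conze--Lesigne systems, \emph{Commun. Amer. Math. Soc.} 4 (2024), 182--229.

\bibitem{JS} A. Jamneshan and P. Spaas, On compact extensions of tracial $W^*$-dynamical systems, \emph{Groups Geom. Dyn.} 19 (2025), 913--955; corrigendum, \emph{ibid.} 20 (2026), 371--380. Our references are to arXiv:2209.10238.

\bibitem{NPS} R. Nicoara, S. Popa, and R. Sasyk, On II$_1$ factors arising from $2$-cocycles of $w$-rigid groups, \emph{J. Funct. Anal.} 242 (2007), 230--246.

\bibitem{OPT} D. Olesen, G. K. Pedersen, and M. Takesaki, Ergodic actions of compact abelian groups, \emph{J. Operator Theory} 3 (1980), 237--269.

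\bibitem{Ri} M. A. Rieffel, Projective modules over higher-dimensional non-commutative tori, \emph{Canad. J. Math.} 40 (1988), 257--338.

\bibitem{Un} B. \"Unal, Norm properties of quantum uniformity measures, arXiv:2610.17454.

\bibitem{Zi} T. Ziegler, Universal characteristic factors and Furstenberg averages, \emph{J. Amer. Math. Soc.} 20 (2007), 53--97.

\end{thebibliography}

\end{document}
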